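\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Ind}{\mathbb{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ip}[2]{\langle #1,\,#2\rangle}
\DeclareMathOperator{\Err}{Err}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\sig}{sig}

\title{\bf The local geometry of bounded-degree testing:\\ Control via nonlinear Kolmogorov widths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider testing whether the mean of a Gaussian vector in $\R^d$ equals a given point, against an arbitrary set of alternatives. For ellipses, Wei and Wainwright related the difficulty of this problem to localized Kolmogorov widths and to a chi-square test on a single subspace. We show that this picture extends to every set and every null vector, provided that the single subspace is replaced by a library of polynomially many, and optimality is measured among tests that threshold a polynomial of bounded degree. Up to a factor $d^\delta$ in the noise level, for any $\delta>0$, the best such test succeeds exactly when a scan of linear projection tests does, and the threshold is given by nonlinear Kolmogorov widths. The lower bound also covers spectral statistics of polynomial size. In particular, we obtain a geometric formula for the exponent of the bounded-degree testing radius at every point of every convex set. The main step is an inequality valid for all random vectors: each moment of the inner product of two independent copies is at most a constant multiple of $d^\delta$ times a moment, of bounded order, of a single normalized quadratic form.
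\end{abstract}

\section{Introduction}

How strong a signal must be before it can be told apart from noise depends on the set in which it is known to lie. A central aim of minimax theory is to read this dependence off the geometry of the set. For estimating a Gaussian mean under a convex constraint, the answer is given by local metric entropy~\cite{NeyEst}. For testing, rates have mostly been found one family at a time, with ellipses, $\ell_p$-bodies and Besov bodies as the classical cases~\cite{IS,Baraud}.

Wei and Wainwright~\cite{WW} asked for a geometric description of the testing radius that reflects both the constraint set and the position of the null vector in it. For ellipses, they bounded the radius from both sides by Kolmogorov widths of the ellipse intersected with a ball around the null. When their bounds match, it is optimal to project the data onto one subspace and threshold its length. Widths play the same role for quadratically convex orthosymmetric sets~\cite{NeyTest,JP}. For general sets, Abdalla, Paouris and Vershynin~\cite{APV} and Zheng and Wang~\cite{ZW} recently showed that the detection radius is determined by an optimization over priors, involving the inner product of two independent draws. That description does not identify a simple family of optimal tests.

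For many alternatives, the information-theoretic radius also appears to be out of reach of efficient algorithms. Polynomials of low degree are the standard proxy for what can be computed~\cite{Hopkins,KWB}, and their power too has mostly been determined case by case. The closest general results that we know concern special models. Yu, Zadik and Zhang~\cite{YZZ} showed that star counts are optimal among constant-degree polynomials for detecting any planted subgraph of a dense random graph. Montanari and Wein~\cite{MW} showed that approximate message passing matches constant-degree polynomials in rank-one matrix estimation.

In this paper, we determine the power of bounded-degree tests against an \emph{arbitrary} set of Gaussian means, up to an arbitrarily small power of the dimension. The answer is again given by Kolmogorov widths, in the nonlinear form introduced by Temlyakov~\cite{Tem}, and it is again attained by linear projection tests. No convexity, symmetry or regularity is assumed.

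\subsection{Some motivating examples}

The following examples show why one subspace is not enough, why a restriction on the tests is natural, and what a general theorem must explain. The noise has variance $\sigma^2$ in each coordinate, and the signal has length $\epsilon$.

\begin{example}[{\bf Sparse signals}]
Suppose that the signal has a single nonzero coordinate. One linear projection test requires $\epsilon^2\gtrsim\sigma^2\sqrt d$. Scanning the $d$ coordinate axes requires only $\epsilon^2\gtrsim\sigma^2\log d$.
\end{example}

\begin{example}[{\bf Rank-one tensors}]\label{ExTensor}
Suppose that the signal is a rank-one tensor of fixed order $j\ge3$, with $d=h^j$ entries. A scan over exponentially many lines succeeds when $\epsilon^2\gtrsim\sigma^2h$, whereas polynomials of bounded degree require $\epsilon^2\gtrsim\sigma^2h^{j/2}$~\cite{KWB}. The second threshold is that of the ordinary chi-square test.
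\end{example}

\begin{example}[{\bf Detection of a coded transmission}]\label{ExCode}
Suppose that the signal is $\mu$ times an unknown word of a binary linear code, written in $\{-1,1\}^d$. Each parity check of weight $k$ gives a monomial of degree $k$ with mean $\mu^k$. If there are $J$ such checks, then the mean of their sum exceeds its null standard deviation once $\mu^2\ge\sigma^2J^{-1/k}$. For $J\gg d^{k/2}$, this is far below the chi-square threshold, and the statistic makes no evident use of any subspace.
\end{example}

\subsection{Problem formulation}

Let $d\ge2$. We observe $y=\theta+\sigma g$, where $g\sim N(0,I_d)$ and $\sigma>0$ is known. After subtracting the null vector, the problem is to test
\begin{align*}
\mathcal H_0:\theta=0\qquad\text{versus}\qquad\mathcal H_1:\theta\in\Theta
\end{align*}
for a given set $\Theta\subset\R^d$. The uniform error of a test $\psi:\R^d\to\{0,1\}$ is
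\begin{align*}
\Err(\psi;\Theta):=\E_0[\psi(y)]+\sup_{\theta\in\Theta}\E_\theta[1-\psi(y)],
\end{align*}
where the supremum is zero if $\Theta$ is empty. We write $\Psi_D$ for the class of \emph{tests of degree $D$}, namely those of the form $\Ind[f(y)\ge0]$ for a polynomial $f$ of degree at most $D$. We place no condition on the mean or variance of $f$.

The local problem of~\cite{WW} is specified by a set $\cK$, a null vector $\theta^*\in\cK$ and a separation $\epsilon>0$. It corresponds to
\begin{align*}
\Theta_\epsilon:=\{\theta-\theta^*\mid\theta\in\cK,\ \|\theta-\theta^*\|_2\ge\epsilon\}.
\end{align*}
For an error level $\rho\in(0,1)$, the \emph{local testing radius of degree $D$} is
\begin{align*}
\epsilon_D(\theta^*;\cK):=\inf\Big\{\epsilon>0\ \Big|\ \inf_{\psi\in\Psi_D}\Err(\psi;\Theta_\epsilon)\le\rho\Big\}.
\end{align*}

\subsection{Overview of our results}

Section~\ref{SecBack} introduces a quantity $W_N(\Theta)$ that measures how well $\Theta$ is captured by $N$ subspaces. Theorem~\ref{ThmUpper} shows that a scan of projection tests succeeds when $W_N(\Theta)$ is somewhat larger than $\sigma^2$; this part is routine. Our main result, Theorem~\ref{ThmLower}, is the converse. If $W_N(\Theta)\le d^{-\delta}\sigma^2$ for a suitable $N$ polynomial in $d$, then every test of degree $D$ is asymptotically powerless. The converse rests on a comparison of moments, Theorem~\ref{ThmMoment}. These results and their consequences are stated in Section~\ref{SecMain} and proved in Section~\ref{SecProofs}, with three lemmas deferred to the appendices. Throughout, the degree is arbitrary but does not grow with $d$.

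\section{Background}\label{SecBack}

We write $\|T\|_\op$, $\|T\|_F$ and $\|T\|_{S_p}$ for the operator, Frobenius and Schatten norms of a matrix, $|T|=(T^\top T)^{1/2}$, and $\preceq$ for the positive semidefinite order. The $L^p$-norm of a random variable is $\|\cdot\|_{L^p}$. All projections are orthogonal.

\subsection{Scans of linear projection tests}

A \emph{library} is a finite set $\cL$ of nonzero projections of $\R^d$, possibly of different ranks. Given a threshold $\beta$, its \emph{scan test} is
\begin{align}\label{EqScan}
y\mapsto\Ind\Big[\max_{\Pi\in\cL}Z_\Pi(y)\ge\beta\Big],
\qquad\text{where}\quad
Z_\Pi(y):=\frac{\|\Pi y\|_2^2/\sigma^2-\rank\Pi}{\sqrt{\rank\Pi}}.
\end{align}
A library of size one gives the linear projection test of~\cite{WW}. Aggregating several such tests is a standard device in adaptive testing~\cite{BHL}. Once the library is given, the scan takes $O(d^2|\cL|)$ arithmetic operations.

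\subsection{Nonlinear Kolmogorov width}

The \emph{nonlinear Kolmogorov width}~\cite{Tem} of $\Theta$ is
\begin{align*}
\omega_{k,N}(\Theta):=\inf_{\cL}\ \sup_{\theta\in\Theta}\ \min_{\Pi\in\cL}\|\theta-\Pi\theta\|_2,
\end{align*}
where $\cL$ ranges over libraries of at most $N$ projections of rank $k$. The case $N=1$ is the usual Kolmogorov width. Different parts of $\Theta$ may call for different ranks, so we combine all ranks in the \emph{width index}
\begin{align}\label{EqW}
W_N(\Theta):=\sup_{|\cL|\le N}\ \inf_{\theta\in\Theta}\ \max_{\Pi\in\cL}\frac{\|\Pi\theta\|_2^2}{\sqrt{\rank\Pi}},
\end{align}
with $W_N(\emptyset)=\infty$. The Pythagorean theorem relates the two notions. Suppose that $\Theta$ lies on the sphere of radius $\epsilon$. If $W_N(\Theta)>w$, then $\Theta$ is a union of pieces $\Theta^{(k)}$, at most one for each rank $k$, such that
\begin{align*}
\omega_{k,N}^2(\Theta^{(k)})\le\epsilon^2-w\sqrt k.
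\end{align*}
Conversely, any such decomposition gives $W_{dN}(\Theta)\ge w$.

\section{Main results and their consequences}\label{SecMain}

\subsection{Upper bound on the testing error}

\begin{theorem}\label{ThmUpper}
Let $\Theta\subset\R^d$ and $\rho\in(0,1)$, and let $N,q$ be positive integers.
\begin{enumerate}
\item[(a)] If $W_N(\Theta)>32\,\sigma^2\log(4N/\rho)$, then a scan of at most $N$ projections has uniform error at most $\rho$.
\item[(b)] If $W_N(\Theta)>32\,N^{1/(2q)}\sigma^2\log(4N/\rho)$, then a test of degree $4q$ has uniform error at most $\rho$.
\end{enumerate}
\end{theorem}

\noindent See Section~\ref{SecUpper} for the proof.

\subsection{Lower bound on the testing error}

\begin{theorem}\label{ThmLower}
For every integer $D\ge1$ and every $\delta>0$, there are an integer $b$ and a constant $C$, depending only on $(D,\delta)$, with the following property. Let $\Theta\subset\R^d$ be any set such that
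\begin{align*}
W_{d^b}(\Theta)\le d^{-\delta}\sigma^2.
\end{align*}
\begin{enumerate}
\item[(a)] Every test $\psi\in\Psi_D$ satisfies $\Err(\psi;\Theta)\ge1-Cd^{-\delta/(4D+4)}$.
\item[(b)] There is a random vector $X$ in $\Theta$, independent of $g$, such that
\begin{align*}
\E\|A(X+\sigma g)-A(\sigma g)\|_\op\le Cd^{-\delta/4}\,\E\|A(\sigma g)\|_\op
\end{align*}
for every matrix $A(y)$ with at most $d^D$ rows whose entries are polynomials of degree at most $D$.
\end{enumerate}
\end{theorem}

\noindent See Section~\ref{SecLower} for the proof. Part (b) concerns spectral methods. The signal moves every singular value of $A(y)$ by a vanishing fraction of the null norm of the matrix, so it cannot create an outlier separated by a constant factor. Tests based on finer fluctuations of the spectrum are not addressed.

The proof rests on an inequality that does not involve the noise. For a random vector $X$ in $\R^d$ and $u\ge1$, define
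\begin{align*}
\Gamma_u(X):=\sup_{\|Q\|_F\le1}\|X^\top QX\|_{L^u}.
\end{align*}

\begin{theorem}\label{ThmMoment}
For every $p\ge1$ and $\delta>0$, there are an integer $u$ and a constant $C$, depending only on $(p,\delta)$, such that every random vector $X$ in $\R^d$ and an independent copy $X'$ satisfy
\begin{align}\label{EqMoment}
\|\ip{X}{X'}\|_{L^p}\le C\,d^{\delta}\,\Gamma_u(X).
\end{align}
\end{theorem}

\noindent See Section~\ref{SecMoment} for the proof.

\paragraph{Remarks:} The Cauchy--Schwarz inequality gives~\eqref{EqMoment} with $\sqrt d$ in place of $d^\delta$. In the other direction, $\Gamma_u(X)\le\|\ip{X}{X'}\|_{L^{2u}}$ for every even $u$, since
\begin{align*}
\E(X^\top QX)^u=\ip{\E(XX^\top)^{\otimes u}}{Q^{\otimes u}}\le\big(\E\ip{X}{X'}^{2u}\big)^{1/2}.
\end{align*}
For a given prior, the moments of $\ip{X}{X'}$ determine the norm of the low-degree likelihood ratio~\cite{KWB}. Theorem~\ref{ThmMoment} therefore reduces every bounded-degree calculation of this kind, up to a factor $d^\delta$, to a calculation about quadratic forms.

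For fixed $u$, the power of $d$ in~\eqref{EqMoment} cannot be removed. Let $X=\xi_1\otimes\cdots\otimes\xi_j$, where the $\xi_i$ are independent and uniform on $\{-1,1\}^h$. Bonami's inequality~\cite{Bonami} and the tensorization bound~\eqref{EqTensorize} give, for $u\ge2$,
\begin{align}\label{EqTensorEx}
\Gamma_u(X)\le(\sqrt h+\sqrt2\,u)^j,
\qquad\text{whereas}\qquad
\|\ip{X}{X'}\|_{L^4}=(3h^2-2h)^{j/4}.
\end{align}
With $h=200u^2$, the second quantity exceeds the first by a factor of at least $(13/11)^j\ge d^{c/\log u}$, where $c>0$ is universal.

\subsection{Some consequences of our results}

\subsubsection{Testing at a point of a convex set}

Define the \emph{critical radius}
\begin{align*}
\epsilon^*_N(\theta^*;\cK):=\inf\{\epsilon>0\mid W_N(\Theta_\epsilon)\ge\sigma^2\}.
\end{align*}
For convex $\cK$, only the points of $\Theta_\epsilon$ of length exactly $\epsilon$ matter in this definition. If one subspace of dimension $k$ approximates them within $\epsilon/\sqrt2$, then $W_1(\Theta_\epsilon)\ge\epsilon^2/(2\sqrt k)$. This recovers the condition $\epsilon^2\gtrsim\sigma^2\sqrt k$ of~\cite{WW}.

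\begin{corollary}\label{CorConvex}
Fix $\rho\in(0,1)$ and $\delta>0$. The following hold for all sufficiently large $d$, uniformly over convex sets $\cK\subset\R^d$, vectors $\theta^*\in\cK$ and noise levels $\sigma$.
\begin{enumerate}
\item[(a)] For each $D$ there is $b=b(D,\delta)$ such that $\epsilon_D(\theta^*;\cK)\ge d^{-\delta}\epsilon^*_{d^b}(\theta^*;\cK)$.
\item[(b)] For each $b$ there is $D=D(b,\delta)$ such that $\epsilon_D(\theta^*;\cK)\le d^{\delta}\epsilon^*_{d^b}(\theta^*;\cK)$.
\end{enumerate}
\end{corollary}

\noindent See Section~\ref{SecCor} for the proof. Thus, along any sequence of convex problems indexed by $d$, the exponent of the testing radius is given exactly by the geometry:
\begin{align*}
\inf_D\ \limsup_{d\to\infty}\frac{\log(\epsilon_D/\sigma)}{\log d}
=\inf_b\ \limsup_{d\to\infty}\frac{\log(\epsilon^*_{d^b}/\sigma)}{\log d}.
\end{align*}

To illustrate, let $\cK$ be the convex hull of the unit rank-one tensors in Example~\ref{ExTensor}, and let $\theta^*=0$. Any random vector $X$ in a set $\Theta$ gives $W_N(\Theta)\le N^{1/u}\Gamma_u(X)$, as one sees by bounding the maximum in~\eqref{EqW} by an $\ell_u$-norm. Rescaling the vector in~\eqref{EqTensorEx} and taking $u$ large shows that $W_{d^b}(\Theta_\epsilon)\le\epsilon^2d^{-1/2+o(1)}$ for fixed $b$ and $\epsilon\le1$. The identity projection attains $\epsilon^2d^{-1/2}$, and we recover the exponent quoted in that example.

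\subsubsection{Replacing a given test by a scan}

Because $\Theta$ is arbitrary, we may take it to be the set of all vectors that a given test detects. This yields an approximate complete class theorem.

\begin{corollary}\label{CorComplete}
Fix $D$, $\delta>0$ and $\rho\in(0,1)$. There is an integer $b$ such that the following holds for all sufficiently large $d$. For every $\psi\in\Psi_D$ there is a scan $\phi$ of at most $d^b$ projections with $\E_0[\phi]\le\rho$ and
\begin{align*}
\E_\theta[\psi]\ge\E_0[\psi]+\rho
\quad\Longrightarrow\quad
\E_{d^\delta\theta}[\phi]\ge1-\rho
\qquad\text{for all }\theta\in\R^d.
\end{align*}
\end{corollary}

\noindent See Section~\ref{SecCor} for the proof. In particular, for every code, the parity-check statistic of Example~\ref{ExCode} can be replaced by a scan of polynomially many subspaces.

\section{Proofs of main results}\label{SecProofs}

In the proofs of Theorems~\ref{ThmUpper} and~\ref{ThmLower}, we rescale so that $\sigma=1$.

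\subsection{Proof of Theorem~\ref{ThmUpper}}\label{SecUpper}

Let $\ell=\log(4N/\rho)>1$, and choose a library $\cL$ that witnesses the assumed bound on $W_N(\Theta)$. For $\Pi\in\cL$ of rank $k$, we have
\begin{align*}
Z_\Pi(\theta+g)=\mu+\frac{2\ip{\Pi\theta}{g}}{\sqrt k}+Z_\Pi(g),
\qquad\text{where}\quad\mu:=\frac{\|\Pi\theta\|_2^2}{\sqrt k}.
\end{align*}
By the chi-square bounds of~\cite[Lemma 1]{LM}, each of the events $\{Z_\Pi(g)\ge4\ell\}$ and $\{Z_\Pi(g)\le-2\sqrt\ell\}$ has probability at most $e^{-\ell}$. Under the null, therefore, $\max_{\Pi\in\cL}|Z_\Pi|<4\ell$ with probability at least $1-\rho/2$.

Under an alternative $\theta$, some $\Pi\in\cL$ has $\mu\ge32\ell$. The middle term is Gaussian with variance at most $4\mu$. Hence, with probability at least $1-2e^{-\ell}\ge1-\rho/2$,
\begin{align*}
Z_\Pi\ge\mu-\sqrt{8\mu\ell}-2\sqrt\ell\ge\mu/4.
\end{align*}
Part (a) follows by taking $\beta=4\ell$ in~\eqref{EqScan}. Part (b) follows by taking $f=\sum_{\Pi\in\cL}Z_\Pi^{2q}-N(4\ell)^{2q}$.

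\subsection{Proof of Theorem~\ref{ThmLower}}\label{SecLower}

Here we take Theorem~\ref{ThmMoment} as given. The first step converts the absence of a good library into a prior.

\begin{lemma}\label{LemPrior}
Let $u\ge1$ and $N\ge d^{u/2+4}$. If $W_N(\Theta)<w$, then there is a random vector $X$, taking finitely many values in $\Theta$, with $\Gamma_u(X)\le5w\sqrt{1+\log d}$.
\end{lemma}

\noindent See Appendix~\ref{AppPrior} for the proof. We also use two facts from Carbery and Wright~\cite{CW}. If $A$ is a polynomial of degree at most $D$ with values in a normed space, and $f\ne0$ is a real polynomial of degree at most $D$, then for all $q\ge1$ and $a>0$,
\begin{align}\label{EqCW}
\big\|\,\|A(g)\|\,\big\|_{L^q}\le C_{q,D}\,\E\|A(g)\|
\qquad\text{and}\qquad
\Prob\big[|f(g)|\le a\,\E|f(g)|\big]\le C_D\,a^{1/D}.
\end{align}

\paragraph{Choosing the prior:} Let $q=\lceil4D/\delta\rceil$ and $p=2qD$. Take $u$ from Theorem~\ref{ThmMoment} applied with $(p,\delta/8)$, and set $b=u+4$. Lemma~\ref{LemPrior} with $w=2d^{-\delta}$ and Theorem~\ref{ThmMoment} provide a random vector $X$ in $\Theta$ with
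\begin{align*}
\|\ip{X}{X'}\|_{L^p}\le C_1d^{-3\delta/4}.
\end{align*}
The monic Hermite polynomials satisfy $\E H_\alpha(\theta+g)=\theta^\alpha$. Expand a polynomial $F$ of degree at most $p$ in this basis and apply the Cauchy--Schwarz inequality, as in~\cite{KWB}. For every real $z$ with $|z|\le z_0:=d^{3\delta/8}$, this gives
\begin{align}\label{EqHermite}
|\E F(zX+g)|\le\|F(g)\|_{L^2}\Big(\sum_{k=0}^p\frac{z^{2k}\,\E\ip{X}{X'}^k}{k!}\Big)^{1/2}\le e^{C_1/2}\|F(g)\|_{L^2}.
\end{align}

\paragraph{Proof of part (b):} Apply~\eqref{EqHermite} to $F=\tr(AA^\top)^q$, which lies between $\|A\|_\op^{2q}$ and $d^D\|A\|_\op^{2q}$. Together with~\eqref{EqCW}, this yields
\begin{align*}
\E\|A(zX+g)\|_\op\le C_2\,d^{\delta/8}\,\E\|A(g)\|_\op\qquad\text{for }|z|\le z_0.
\end{align*}
The map $z\mapsto A(zX+g)$ is a polynomial of degree at most $D$, with values in the space of random matrices normed by $\E\|\cdot\|_\op$. By Markov's inequality for polynomials, applied to each linear functional, the norm of its derivative on $[-z_0,z_0]$ is at most $D^2/z_0$ times the last bound. Integrating over $[0,1]$ proves part (b).

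\paragraph{Proof of part (a):} The case $f=0$ is trivial, so normalize $\E|f(g)|=1$. Let $a>0$. If the test $\psi=\Ind[f\ge0]$ makes different decisions at $g$ and at $X+g$, then either $|f(g)|\le a$ or $|f(X+g)-f(g)|\ge a$. By~\eqref{EqCW} and part (b) for $1\times1$ matrices,
\begin{align*}
1-\Err(\psi;\Theta)\le\Prob[\psi(g)\ne\psi(X+g)]\le C_D\,a^{1/D}+C_3\,d^{-\delta/4}/a.
\end{align*}
The choice $a=d^{-\delta D/(4D+4)}$ completes the proof.

\subsection{Proof of Theorem~\ref{ThmMoment}}\label{SecMoment}

We show that if a moment of $\ip{X}{X'}$ is much larger than $\Gamma_u(X)$, then certain norms of the moment matrices of $X$ must keep growing, by powers of $d$, as the order increases. They cannot do so indefinitely. The idea of working at an order where higher moments have stopped growing comes from the theory of additively nonsmoothing sets of Bateman and Katz~\cite{BK}. Regularized injective norms and cyclic permutations of replicas, which we also use, are familiar tools in the study of entanglement (e.g.,~\cite{ZCH,CC}). No result from those papers is needed.

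\subsubsection{Statistics on arrays}

Let $M\ge1$ be an integer, and suppose that $0<\E\|X\|_2^{2M}<\infty$. Define
\begin{align*}
\Sigma_M:=\E(XX^\top)^{\otimes M}
\qquad\text{and}\qquad
\Lambda_M(\gamma):=\frac1M\log_d\|\Sigma_M\|_{S_{1/(1-\gamma)}}\quad\text{for }\gamma\in[0,1].
\end{align*}
By H\"older's inequality, $\Lambda_M$ is convex, with slopes in $[-1,0]$. Moreover,
\begin{align}\label{EqEnds}
d^{\Lambda_M(0)}=\big\|\,\|X\|_2^2\,\big\|_{L^M}
\qquad\text{and}\qquad
d^{\Lambda_M(1/2)}=\|\ip{X}{X'}\|_{L^{2M}}.
\end{align}

An \emph{$(m,n)$-array} is the space $(\R^d)^{\otimes mn}$, with its factors arranged in $m$ columns and $n$ rows. Each column is a copy of $(\R^d)^{\otimes n}$. Tensor powers are always formed by stacking rows: if $T$ acts on the $(m,n)$-array, then $T^{\otimes k}$ acts on the $(m,kn)$-array.

We attach two numbers to an operator $T\succeq0$ on the $(m,n)$-array. The first is its \emph{signal}. When $mn$ divides $M$, it is defined as
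\begin{align*}
\sig(T):=\big\|\ip{X^{\otimes mn}}{TX^{\otimes mn}}\big\|_{L^{M/(mn)}}.
\end{align*}
The signal is monotone, homogeneous and subadditive in $T$. Since $\sig(T)^k=\tr(\Sigma_MT^{\otimes k})$ for $k=M/(mn)$, H\"older's inequality for Schatten norms gives
\begin{align}\label{EqSig}
\sig(T)\le d^{\,mn\Lambda_M(\gamma)}\|T\|_{S_{1/\gamma}}\qquad\text{for all }\gamma\in[0,1].
\end{align}
For $n=1$ we have $\tr(\Sigma_mT)\le\sig(T)$. By duality, it follows that
\begin{align}\label{EqMono}
\Lambda_m(\gamma)\le\Lambda_M(\gamma)\qquad\text{whenever $m$ divides $M$.}
\end{align}

The second number measures how strongly the powers of $T$ correlate with a product over the columns:
\begin{align*}
\iota(T):=\sup_{k\ge1}\ \sup_{Q_1,\ldots,Q_m}\Big(\tr\big[T^{\otimes k}(Q_1\otimes\cdots\otimes Q_m)\big]\Big)^{1/k}.
\end{align*}
Here $Q_c\succeq0$ acts on column $c$ of the $(m,kn)$-array and has $\|Q_c\|_F\le1$.

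\begin{lemma}\label{LemIota}
The functional $\iota$ is monotone and homogeneous, and it has the following properties.
\begin{enumerate}
\item[(a)] $d^{-mn/2}\tr T\le\iota(T)\le\|T\|_F$, with equality on the right if $m=1$.
\item[(b)] $\iota(T^{\otimes t})\le\iota(T)^t$ for every positive integer $t$.
\item[(c)] $\iota(PTP)\le\iota(T)$ if $P$ is a tensor product of projections, one on each column.
\item[(d)] $\iota(\tr_cT)\le d^{n/2}\iota(T)$, where $\tr_c$ is the partial trace over column $c$ and $m\ge2$.
\item[(e)] $\iota(\Sigma_m)\le\Gamma_m(X)^m$ for $m\ge2$, where $\Sigma_m$ acts on the $(m,1)$-array.
\end{enumerate}
\end{lemma}

\noindent See Appendix~\ref{AppIota} for the proof. The key step is a refinement of inequality~\eqref{EqSig}. It says that an operator whose signal is nearly as large as possible must have a large value of $\iota$.

\begin{proposition}\label{PropKey}
Let $1/\eta\ge4$ be an integer, and set $\kappa=\eta^2$ and $t=1/\kappa$. Let $m_0\ge1$ and $M=m_0!\,t^{m_0}$. For $\gamma\in[1/4,1/2]$, define
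\begin{align*}
s_+:=\frac{\Lambda_M(\gamma-\eta)-\Lambda_M(\gamma)}{\eta},\qquad
s_-:=\frac{\Lambda_M(\gamma)-\Lambda_M(\gamma+\eta)}{\eta},\qquad
\zeta:=s_+-s_-+4\eta.
\end{align*}
If $d\ge d_0(m_0,\eta)$, then every $T\succeq0$ on the $(m_0,1)$-array satisfies
\begin{align*}
\sig(T)\le d^{\,m_0(\Lambda_M(\gamma)+\kappa\zeta)}\,\|T\|_{S_{1/\gamma}}^{1-\kappa}\,\iota(T)^\kappa.
\end{align*}
\end{proposition}

\noindent We first deduce the theorem, and then prove the proposition in Section~\ref{SecKey}.

\subsubsection{From Proposition~\ref{PropKey} to the theorem}

Fix an integer $L\ge\max\{4,7/\delta\}$, and put $\eta=L^{-2}$, $\kappa=\eta^2$, $t=1/\kappa$ and $H=L^2/\kappa$. Define
\begin{align*}
m_1=\lceil p\rceil+1,\qquad m_{l+1}=m_l!\,t^{m_l},\qquad u=m_{H+1}.
\end{align*}
By homogeneity we may assume that $\Gamma_u(X)=1$, the values $0$ and $\infty$ being trivial. The choice $Q=I/\sqrt d$ gives $\|\,\|X\|_2^2\,\|_{L^u}\le\sqrt d$. This settles the theorem for bounded $d$, so we assume that $d\ge\max_{l\le H}d_0(m_l,\eta)$. By~\eqref{EqEnds}, we may also assume that $\Lambda_{m_1}(1/2)\ge0$.

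Consider the grid $\gamma_i=1/2-i\eta$ for $0\le i<L$. By~\eqref{EqEnds} and~\eqref{EqMono}, each $\Lambda_{m_l}(\gamma_i)$ is nondecreasing in $l\le H+1$ and lies in $[0,1/2]$. Summing over $i$, we find an index $l\le H$ for which $m=m_l$ and $M=m_{l+1}$ satisfy
\begin{align}\label{EqStable}
\Lambda_M(\gamma_i)\le\Lambda_m(\gamma_i)+\kappa/L\qquad\text{for all }i.
\end{align}
The differences $s_+-s_-$ at the $L$ grid points telescope to at most one. We may therefore fix a grid point $\gamma$ with $\zeta\le1/L+4\eta\le2/L$.

Let $a=\gamma/(1-\gamma)$, so that $0\le1-a\le4/L$. Let $\lambda=d^{\,m\Lambda_m(\gamma)}$ and $\bar\Sigma=\Sigma_m/\lambda$, so that $\tr\bar\Sigma^{1+a}=1$. Define $T$ as $\bar\Sigma^a$ times the spectral projection of $\bar\Sigma$ for the eigenvalues that are at least $d^{-m}/2$. The discarded eigenvalues sum to at most $1/2$. Consequently,
\begin{align*}
\|T\|_{S_{1/\gamma}}\le1,\qquad
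\sig(T)\ge\tr(\Sigma_mT)\ge\lambda/2,\qquad
T\preceq(2d^m)^{1-a}\,\Sigma_m/\lambda.
\end{align*}
By Lemma~\ref{LemIota}(e), the last relation gives $\iota(T)\le2d^{4m/L}/\lambda$. Proposition~\ref{PropKey} with $m_0=m$ and inequality~\eqref{EqStable} now yield
\begin{align*}
\lambda/2\le\lambda\,d^{3m\kappa/L}\big(2d^{4m/L}/\lambda\big)^\kappa,
\end{align*}
and hence $\lambda\le4^{1/\kappa}d^{7m/L}$. We conclude that
\begin{align*}
\|\ip{X}{X'}\|_{L^p}\le d^{\Lambda_m(1/2)}\le\lambda^{1/m}\le4^{1/\kappa}d^\delta.
\end{align*}

\subsubsection{Main portion of proof}\label{SecKey}

It remains to prove Proposition~\ref{PropKey}. We take an extremal counterexample with as few columns as possible and compare it with two competitors. One is obtained by deleting a column, and the other by joining $t$ copies along that column. Together they confine each column to a subspace of small dimension, which forces $\iota$ to be large.

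Write $\Lambda=\Lambda_M(\gamma)$ and $\alpha=(1-\kappa)\gamma$, and note that $0\le s_-\le s_+\le1$. The notation $A\lessapprox B$ means that $A\le C(\log d)^CB$, where $C$ depends only on $(m_0,\eta)$.

\paragraph{Step 1: An extremal projection.} Let $\nu(T):=\|T\|_{S_{1/\gamma}}^{1-\kappa}\iota(T)^\kappa$, and let $K(m,n)$ be the smallest constant such that
\begin{align*}
\sig(T)\le K(m,n)\,\nu(T)\qquad\text{for all $T\succeq0$ on the $(m,n)$-array.}
\end{align*}
Since $\|T\|_{S_{1/\gamma}}\le\|T\|_F\le\tr T$, inequality~\eqref{EqSig} and Lemma~\ref{LemIota}(a) give
\begin{align}\label{EqCrude}
K(m,n)\le d^{\,mn(\Lambda+\kappa/2)}\qquad\text{and}\qquad K(1,n)\le d^{\,n\Lambda}.
\end{align}
For $1\le m\le m_0$, define
\begin{align*}
\Phi_m:=\max_{0\le j\le m_0}\big\{t^{-j}\log_dK(m,t^j)-\kappa j\big\}.
\end{align*}
All the sizes $mt^j$ that occur here divide $M$. It suffices to show that $\Phi_m\le m(\Lambda+\kappa\zeta)$ for every $m\le m_0$.

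Suppose not, and let $m$ be the smallest exception. Let $j$ attain the maximum in $\Phi_m$, and put $n=t^j$ and $K=K(m,n)$. By~\eqref{EqCrude}, we have $m\ge2$ and $j<m/2$, so that $j+1\le m_0$. Our assumption, the optimality of $j$ and the minimality of $m$ give, respectively,
\begin{align}\label{EqThree}
K>d^{\,mn(\Lambda+\kappa\zeta)},\qquad
K(m,tn)^{1/t}\le d^{\kappa n}K,\qquad
K(m-1,n)\le d^{-n\Lambda}K.
\end{align}

We claim that some projection $\Pi$ on the $(m,n)$-array, of rank $r\ge1$, satisfies
\begin{align}\label{EqProj}
K\,r^\alpha\iota(\Pi)^\kappa=K\nu(\Pi)\lessapprox\sig(\Pi).
\end{align}
Indeed, take $T\succeq0$ with $\|T\|_\op=1$ and $\sig(T)\ge K\nu(T)/2$. Let $E_i$ be its spectral projection for the interval $(2^{-i},2^{1-i}]$. Then
\begin{align*}
T\preceq d^{-mn}I+\sum_{1\le i\le1+mn\log_2d}2^{1-i}E_i.
\end{align*}
Each term $T'$ on the right has $\nu(T')\le2\nu(T)$. For the terms of the sum, this holds because $2^{-i}E_i\preceq T$. For the first term, it holds because $\nu(d^{-mn}I)\le d^{-mn/2}\le\nu(T)$. Subadditivity of the signal now gives~\eqref{EqProj}.

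\paragraph{Step 2: Levels of the marginals.} For a column $c$, let $\Pi_c$ be the partial trace of $\Pi$ over all other columns, and let $\Pi_{-c}=\tr_c\Pi$. Both marginals have trace $r$ and spectrum in $[0,d^{mn}]$. A \emph{level} of a marginal is a pair $(P,\tau)$, where $\tau=2^id^{-mn}$ for an integer $i\ge0$, and $P\ne0$ is the spectral projection of the marginal for $(\tau/2,\tau]$ if $i\ge1$, or for $[0,\tau]$ if $i=0$. Each marginal has at most $2mn\log_2d+2$ levels, and their projections sum to the identity. We have
\begin{subequations}
\begin{align}
\rank P&\le2r/\tau&&\text{for every level,}\label{EqLevelA}\\
\iota(P)&\le2d^{n/2}\iota(\Pi)/\tau&&\text{for every level of $\Pi_{-c}$.}\label{EqLevelB}
\end{align}
\end{subequations}
For $i\ge1$, the marginal dominates $\tau P/2$, so these bounds follow by taking traces and by Lemma~\ref{LemIota}(d). For $i=0$, they follow from $\rank P\le d^{mn}$, $\iota(P)\le d^{mn/2}$ and $\iota(\Pi)\ge d^{-mn/2}$.

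Write $x=X^{\otimes mn}$. Decomposing the identity on every column and using the triangle inequality, we can choose a level $(P_c,\tau_c)$ of each $\Pi_c$ such that $P:=P_1\otimes\cdots\otimes P_m$ satisfies
\begin{align}\label{EqPattern}
\sig(\Pi)\lessapprox\|\ip{\Pi x}{Px}\|_{L^{M/(mn)}}.
\end{align}

\paragraph{Step 3: Every column has small rank.} We show that, for large $d$,
\begin{align}\label{EqRank}
\rank P_c\le d^{\,n(s_++6\eta)}\qquad\text{for every column }c.
\end{align}
Fix $c$, and write $P=P_c\otimes P'$, where $P'$ is the product over the other columns. Decomposing the identity on those columns, we find a level $(P_{-c},\tau_{-c})$ of $\Pi_{-c}$ such that
\begin{align*}
\sig(\Pi)\lessapprox\|\ip{V}{Px}\|_{L^{M/(mn)}},
\qquad\text{where}\quad V:=(P_c\otimes P_{-c})\Pi x.
\end{align*}
We regard $V$ as a matrix, with one index for column $c$ and one for the remaining columns. Since $x$ is a product vector,
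\begin{align*}
|\ip{V}{Px}|\le\|V\|_\op\,\|P_cX^{\otimes n}\|_2\,\|P_{-c}P'X^{\otimes(m-1)n}\|_2.
\end{align*}
Put $T_-:=P'P_{-c}P'$, an operator on the $(m-1,n)$-array. H\"older's inequality with the exponents $\frac{2M}{mn}$, $\frac{2M}{n}$ and $\frac{2M}{(m-1)n}$ gives
\begin{align}\label{EqHolder}
\sig(\Pi)^2\lessapprox\big\|\,\|V\|_\op^2\,\big\|_{L^{M/(mn)}}\,\sig(P_c)\,\sig(T_-).
\end{align}
The next lemma realizes the first factor as the signal of an operator on a taller array.

\begin{lemma}\label{LemCycle}
There is a nonrandom operator $T_+\succeq0$ on the $(m,tn)$-array such that
\begin{align*}
\ip{x^{\otimes t}}{T_+x^{\otimes t}}\ge\|V\|_\op^{2t},\qquad
\|T_+\|_{S_{1/\gamma}}\le d^n(\tau_c\tau_{-c})^{\gamma t},\qquad
T_+\preceq(d^n\tau_{-c})^t\,\Pi^{\otimes t}.
\end{align*}
\end{lemma}

\noindent See Appendix~\ref{AppCycle} for the proof. We now bound the three factors in~\eqref{EqHolder}. First, Lemma~\ref{LemCycle}, Lemma~\ref{LemIota}(b), the second bound in~\eqref{EqThree} and the relation $1/t=\kappa$ give
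\begin{align*}
\big\|\,\|V\|_\op^2\,\big\|_{L^{M/(mn)}}
\le\sig(T_+)^{1/t}
\le d^{3\kappa n}K\,(\tau_c\tau_{-c})^\alpha\big(\tau_{-c}\,\iota(\Pi)\big)^\kappa.
\end{align*}
Second, let $k_c:=2r/\tau_c$, so that $k_c\ge\rank P_c\ge1$ by~\eqref{EqLevelA}. Inequality~\eqref{EqSig} at the parameter $\gamma-\eta$ gives
\begin{align*}
\sig(P_c)\le d^{\,n(\Lambda+\eta s_+)}k_c^{\gamma-\eta}.
\end{align*}
Third, the last bound in~\eqref{EqThree}, Lemma~\ref{LemIota}(c) and the bounds~\eqref{EqLevelA}--\eqref{EqLevelB} give
\begin{align*}
\sig(T_-)\le d^{-n\Lambda}K\Big(\frac{2r}{\tau_{-c}}\Big)^\alpha\Big(\frac{2d^{n/2}\iota(\Pi)}{\tau_{-c}}\Big)^\kappa.
\end{align*}
Substitute these three bounds and~\eqref{EqProj} into~\eqref{EqHolder}. The quantities $K$, $\iota(\Pi)$, $\tau_{-c}$ and $\Lambda$ all cancel, leaving
\begin{align*}
k_c^{\,\alpha-\gamma+\eta}\lessapprox d^{\,n(\eta s_++7\kappa/2)}.
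\end{align*}
The exponent on the left equals $\eta-\kappa\gamma$, which is at least $\eta(1-\eta/2)$. For large $d$, it follows that
\begin{align*}
\frac1n\log_dk_c\le\frac{s_++4\eta}{1-\eta/2}\le s_++6\eta,
\end{align*}
which proves~\eqref{EqRank}.

\paragraph{Step 4: The contradiction.} Let $v:=\tr(\Pi P)\le r$. Taking $k=1$ and $Q_c=P_c/\sqrt{\rank P_c}$ in the definition of $\iota$, we obtain from~\eqref{EqRank} that
\begin{align}\label{EqIotaLow}
\iota(\Pi)\ge v\,d^{-mn(s_++6\eta)/2}.
\end{align}
Since $|\ip{\Pi x}{Px}|\le\|\Pi x\|_2\|\Pi Px\|_2$, inequality~\eqref{EqPattern} and the Cauchy--Schwarz inequality give $\sig(\Pi)\lessapprox\sig(P\Pi P)$. The operator $P\Pi P$ has eigenvalues in $[0,1]$ and trace $v$. We apply~\eqref{EqSig} to it at the parameter
\begin{align*}
\gamma':=\alpha+\kappa=\gamma+\kappa(1-\gamma)\in[\gamma+\kappa/2,\ \gamma+\eta].
\end{align*}
By convexity, $\Lambda_M(\gamma')\le\Lambda-\kappa s_-/2$. Therefore
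\begin{align}\label{EqSigUp}
\sig(\Pi)\lessapprox d^{\,mn(\Lambda-\kappa s_-/2)}\,v^{\alpha+\kappa},
\end{align}
and in particular $v>0$. When we combine~\eqref{EqProj}, \eqref{EqIotaLow} and~\eqref{EqSigUp} with $r\ge v$, the powers of $v$ cancel, and we are left with
\begin{align*}
K\lessapprox d^{\,mn(\Lambda+\kappa(s_+-s_-)/2+3\kappa\eta)}\le d^{\,mn(\Lambda+\kappa\zeta-\kappa\eta)}.
\end{align*}
For large $d$, this contradicts the first bound in~\eqref{EqThree}. This proves Proposition~\ref{PropKey}, and with it Theorem~\ref{ThmMoment}.

\subsection{Proofs of Corollaries~\ref{CorConvex} and~\ref{CorComplete}}\label{SecCor}

For convex $\cK$ and $\lambda\ge1$, we have $\Theta_{\lambda\epsilon}\subset\lambda\Theta_\epsilon$, and hence $W_N(\Theta_{\lambda\epsilon})\ge\lambda^2W_N(\Theta_\epsilon)$. Let $N=d^b$. If $\epsilon<d^{-\delta}\epsilon_N^*$, then $W_N(\Theta_\epsilon)\le d^{-2\delta}\sigma^2$. With $b$ taken from Theorem~\ref{ThmLower}, every test of degree $D$ then has error at least $(1+\rho)/2$ for large $d$. If $\epsilon>d^\delta\epsilon_N^*$, then $W_N(\Theta_\epsilon)\ge d^{2\delta}\sigma^2$, and Theorem~\ref{ThmUpper}(b) applies with $q=\lceil b/\delta\rceil$ for large $d$. This proves Corollary~\ref{CorConvex}.

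For Corollary~\ref{CorComplete}, let $\Theta=\{\theta\mid\E_\theta[\psi]\ge\E_0[\psi]+\rho\}$. If $\Theta$ is nonempty, then $\Err(\psi;\Theta)\le1-\rho$, so Theorem~\ref{ThmLower} forces $W_{d^b}(\Theta)>d^{-\delta}\sigma^2$ for large $d$. The same bound is trivial if $\Theta$ is empty. Hence $W_{d^b}(d^\delta\Theta)>d^\delta\sigma^2$, and Theorem~\ref{ThmUpper}(a) supplies the scan.

\section{Discussion}

We have shown that the link between testing and Kolmogorov widths holds for arbitrary sets of Gaussian means, once attention is restricted to tests of bounded degree. Up to a factor $d^\delta$, such a test can detect a set of signals precisely when polynomially many subspaces capture enough of their energy.

Several questions remain open. Our bound on the exponent $b$ is of tower type in $1/\delta$, whereas the example~\eqref{EqTensorEx} only forces the order $u$ in Theorem~\ref{ThmMoment} to be exponential in $1/\delta$. Because of this loss, we do not cover degrees of order $\log d$, which are the ones in the usual low-degree conjecture. It is natural to ask whether libraries of quasi-polynomial size suffice there. Our proof also gives no efficient way of finding the library from a description of $\Theta$. Finally, the lower bound concerns polynomial and spectral statistics, and not all efficient algorithms, which can outperform low-degree polynomials on specially constructed problems~\cite{HW}.

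\appendix

\section{Proof of Lemma~\ref{LemPrior}}\label{AppPrior}

Rescale so that $w=1$. Let $\Theta'=\{\theta\in\Theta\mid\|\theta\|_2^2<\sqrt d\}$, and let $\Theta''$ be a maximal $1$-separated subset of $\Theta'$. By a volume comparison, $|\Theta''|\le(1+2d^{1/4})^d\le e^{2d^2}$. Say that a projection $\Pi$ of rank $k\ge1$ \emph{catches} $\theta$ if $\|\Pi\theta\|_2\ge2k^{1/4}$, and set $\beta=d^{-u/2}$.

Suppose that in every nonempty subset of $\Theta''$, some projection catches at least a fraction $\beta$ of the points. Choosing greedily, we catch all of $\Theta''$ with at most $\lceil2d^2/\beta\rceil$ projections. Every $\theta\in\Theta'$ then has $\|\Pi\theta\|_2\ge2k^{1/4}-1\ge k^{1/4}$ for one of them. The identity does the same for $\Theta\setminus\Theta'$. This library has size at most $d^{u/2+4}$, which contradicts $W_N(\Theta)<1$.

Hence there is a nonempty subset of $\Theta''$ whose uniformly random element $X$ is caught by each projection with probability less than $\beta$. For every projection $\Pi$ of rank $k$, we then have
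\begin{align*}
\big\|\,\|\Pi X\|_2^2\,\big\|_{L^u}\le4\sqrt k+\beta^{1/u}\sqrt d\le5\sqrt k.
\end{align*}
In bounding $\Gamma_u(X)$, we may replace $Q$ first by its symmetric part and then by its absolute value, so that $Q\succeq0$. Let $\lambda_1\ge\cdots\ge\lambda_d$ be its eigenvalues, let $\lambda_{d+1}=0$, and let $\Pi_k$ project onto its first $k$ eigenvectors. Then $Q=\sum_k(\lambda_k-\lambda_{k+1})\Pi_k$, and so
\begin{align*}
\|X^\top QX\|_{L^u}\le5\sum_{k=1}^d\lambda_k(\sqrt k-\sqrt{k-1})\le5\Big(\sum_{k=1}^d\frac1k\Big)^{1/2}\le5\sqrt{1+\log d}.
\end{align*}

\section{Proofs for Theorem~\ref{ThmMoment}}

\subsection{Proof of Lemma~\ref{LemIota}}\label{AppIota}

Homogeneity is clear. Monotonicity holds because $0\preceq T\preceq T'$ implies $T^{\otimes k}\preceq(T')^{\otimes k}$. In part (a), the lower bound comes from $k=1$ and $Q_c=d^{-n/2}I$. The upper bound is the Cauchy--Schwarz inequality, and for $m=1$ it is attained by taking $Q_1$ proportional to $T$. Part (b) follows from $(T^{\otimes t})^{\otimes k}=T^{\otimes tk}$. For part (c), compressing each $Q_c$ by a projection preserves positivity and does not increase its Frobenius norm. For part (d), place on column $c$ the identity, whose Frobenius norm is $d^{kn/2}$.

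Part (e) uses the classical tensorization argument for hypercontractive inequalities~\cite{Bonami}. Let $Y_1,Y_2,\ldots$ be independent copies of $XX^\top$. We claim that for every $u\ge2$ and every operator $Q$ on $(\R^d)^{\otimes k}$,
\begin{align}\label{EqTensorize}
\|\ip{Q}{Y_1\otimes\cdots\otimes Y_k}\|_{L^u}\le\Gamma_u(X)^k\|Q\|_F.
\end{align}
Write $Q=\sum_iQ^{(i)}\otimes E_i$, where $(E_i)$ is an orthonormal basis of $d\times d$ matrices, and put $Y=Y_1\otimes\cdots\otimes Y_{k-1}$. Conditioning on $Y$ and then applying the triangle inequality in $L^{u/2}$, we bound the left side by
\begin{align*}
\Gamma_u(X)\,\Big\|\Big(\sum_i\ip{Q^{(i)}}{Y}^2\Big)^{1/2}\Big\|_{L^u}
\le\Gamma_u(X)\Big(\sum_i\|\ip{Q^{(i)}}{Y}\|_{L^u}^2\Big)^{1/2}.
\end{align*}
The claim follows by induction on $k$. H\"older's inequality then gives
\begin{align*}
\tr\big[\Sigma_m^{\otimes k}(Q_1\otimes\cdots\otimes Q_m)\big]
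=\E\prod_{c=1}^m\ip{Q_c}{Y_1\otimes\cdots\otimes Y_k}\le\Gamma_m(X)^{km}.
\end{align*}

\subsection{Proof of Lemma~\ref{LemCycle}}\label{AppCycle}

View the $(m,tn)$-array as $t$ copies of the $(m,n)$-array. Let $S$ be the orthogonal operator that permutes the $t$ copies of column $c$ cyclically and fixes the other columns. With $R=P_c\otimes P_{-c}$, define
\begin{align*}
G:=(\Pi R)^{\otimes t}\,S\,(R\Pi)^{\otimes t},\qquad
T_+:=\tfrac12\big(|G|+|G^\top|\big),\qquad
U:=R\Pi R.
\end{align*}
We have $0\preceq U\preceq I$. The marginals of $U$ satisfy $U_c\preceq P_c\Pi_cP_c\preceq\tau_cI$ and, in the same way, $U_{-c}\preceq\tau_{-c}I$.

We use one identity twice. If a vector $w$ in a tensor product of two Euclidean spaces has the singular value decomposition $w=\sum_a\lambda_ae_a\otimes f_a$, and $\mathcal S$ permutes the $t$ copies of the first space cyclically, then
\begin{align}\label{EqReplica}
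\ip{w^{\otimes t}}{\mathcal Sw^{\otimes t}}=\sum_a\lambda_a^{2t}.
\end{align}
Indeed, on expanding both powers, orthonormality forces all $2t$ indices to agree.

\paragraph{The signal:} By the singular value decomposition, $\ip{z}{Gz}\le\ip{z}{T_+z}$ for every vector $z$. Identity~\eqref{EqReplica} with $w=V$ gives
\begin{align*}
\ip{x^{\otimes t}}{T_+x^{\otimes t}}\ge\ip{V^{\otimes t}}{SV^{\otimes t}}\ge\|V\|_\op^{2t}.
\end{align*}

\paragraph{The Schatten norm:} Write $U=\sum_a\lambda_aE_a\otimes F_a$ with $\lambda_a\ge0$, where the $E_a$ act on column $c$, the $F_a$ act on the other columns, and each family is orthonormal for the Frobenius inner product. There are at most $d^{2n}$ terms. By the Cauchy--Schwarz inequality,
\begin{align*}
\lambda_a=\ip{(E_a^\top\otimes I)U^{1/2}}{(I\otimes F_a)U^{1/2}}
\le\big(\tr[U_cE_aE_a^\top]\,\tr[U_{-c}F_a^\top F_a]\big)^{1/2}
\le\sqrt{\tau_c\tau_{-c}}.
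\end{align*}
Identity~\eqref{EqReplica} with $w=U$ therefore gives
\begin{align*}
\|G\|_F^2=\ip{U^{\otimes t}}{SU^{\otimes t}S^\top}=\sum_a\lambda_a^{2t}\le d^{2n}(\tau_c\tau_{-c})^t.
\end{align*}
Since $\|G\|_\op\le1$ and $\gamma\le1/2$, we obtain
\begin{align*}
\|T_+\|_{S_{1/\gamma}}\le\|G\|_{S_{1/\gamma}}\le\|G\|_F^{2\gamma}\le d^n(\tau_c\tau_{-c})^{\gamma t}.
\end{align*}

\paragraph{The domination:} Write a vector as $z=\sum_ie_i\otimes z_i$, where $(e_i)$ is an orthonormal basis for column $c$. Then
\begin{align*}
\|U^{1/2}z\|_2\le\sum_i\ip{z_i}{U_{-c}z_i}^{1/2}\le(d^n\tau_{-c})^{1/2}\|z\|_2.
\end{align*}
Hence $\|G\|_\op\le\|R\Pi\|_\op^{2t}=\|U\|_\op^t\le(d^n\tau_{-c})^t$. Both $|G|$ and $|G^\top|$ are supported on the range of $\Pi^{\otimes t}$, so $T_+\preceq(d^n\tau_{-c})^t\,\Pi^{\otimes t}$.

\end{document}
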